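# Monotone symplectic six-manifolds with circle actions: beyond the semifree case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a monotone symplectic six-manifold with a Hamiltonian circle action is equivariantly symplectomorphic to a Fano threefold as soon as it is Kähler near the central level of the moment map. This lets us replace semifreeness in Cho's theorem by a one-sided condition that allows unbounded weights. We also prove the equivariant Fine–Panov conjecture when there is a four-dimensional fixed component, when $b_3\neq0$, and when the action extends to a two-torus.

## 1. Introduction

Throughout, $(M,\omega)$ is a closed connected symplectic six-manifold with $[\omega]=c_1(M)$ and an effective Hamiltonian action of $S^1=\mathbb R/\mathbb Z$. The moment map $H$ is normalized so that its value at each fixed point is minus the sum of the weights. Call $M$ **algebraic** if it is equivariantly symplectomorphic to a smooth Fano threefold with a holomorphic circle action and an invariant Kähler form.

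Fine and Panov [FP] conjectured that $M$ is diffeomorphic to a Fano threefold. The stronger form in [Cho, I, Conjecture 1.1] says that $M$ is algebraic. To my knowledge the best previous results are these.

- $M$ is algebraic if the action is semifree. Cho proved this first with an isolated extremum and then in general [Cho]. Kessler and Wardenski [KW] repaired the uniqueness theorem of Gonzalez on which he relied.
- $M$ is algebraic if $b_2(M)=1$ (Tolman [To], McDuff [Mc3]).
- If the action extends to a Hamiltonian $T^2$-action, then $M$ is algebraic when that action is tall [CSS], and diffeomorphic to a Fano threefold when it is GKM [CK].
- In general $M$ is simply connected, and each extremum is a point, a sphere, or diffeomorphic to a del Pezzo surface (Lindsay–Panov [LP]).

We prove the following.

**Theorem 1.** *$M$ is algebraic provided that*

$(\star)$ *no fixed point has weights $(a,-b,-c)$ with $a\ge2$, $b\ge1$, $c\ge0$ and $a\ge b+c$.*

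Condition $(\star)$ restricts only fixed points with $H\le0$, and it suffices that it hold for the inverse action. For example, it holds for the diagonal circle acting on the blow-up of $\mathbb P^3$ along a twisted cubic, whose weights are $\pm(1,1,2)$, $\pm(-1,1,3)$, $\pm(-1,1,2)$.

**Corollary 2.** *$M$ is algebraic in each of the following cases.*

1. *The action is free on one of the two levels $H^{-1}(\pm\frac12)$. This includes all semifree actions.*
2. *There is a four-dimensional fixed component.*
3. *$b_3(M)\ne0$.*
4. *The fixed points are isolated, and those of index two lie strictly below those of index four.*

**Theorem 3.** *If the action extends to an effective Hamiltonian $T^2$-action, then $M$ is algebraic. In particular, every monotone six-manifold with such a $T^2$-action is symplectomorphic to a Fano threefold.*

Equivariance here is asserted for the chosen circle. Both theorems rest on a criterion with no hypothesis on the weights.

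**Theorem 4.** *$M$ is algebraic if and only if some neighbourhood of $H^{-1}(0)$ has an invariant integrable complex structure tamed by $\omega$. If $0$ is a regular value, this holds if and only if the reduced orbifold at level $0$ has a tame integrable complex structure.*

The full conjecture is not proved here. Theorem 4 reduces it to the central level.

The idea is that, moving away from level $0$, the ray spanned by the reduced symplectic class moves in the direction of the canonical class $K$. A complex structure on the reduced space can therefore lose positivity only on $K$-negative curves, and symplectic topology detects these. No classification of fixed point data is used.

Resolutions of reduced spaces were used in [Mc3, LP]. Varying the taming form of a fixed almost complex structure is an idea of McDuff [Mc2]; we use Sullivan's duality [Su] in place of her inflation.

## 2. Preliminaries

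Let $\xi$ generate the action, so $\iota_\xi\omega=-dH$. For regular $t$, the reduced space $(M_t,\omega_t)$ is an orbifold with cyclic isotropy. Its singular locus $\Sigma$ consists of isolated points and smooth *orbifold curves*. Orbifold curves that meet are transverse and have coprime orders. By [LP] and the wall-crossing description below, $b_1(M_t)=0$ and $b^+(M_t)=1$.

On each interval of regular values, the Duistermaat–Heckman theorem and monotonicity give
$$A_t:=[\omega_t]=-K-te. \tag{1}$$
Here $K$ is the orbifold canonical class and $e$ is the Euler class. We use (1) at the endpoints of the interval as well.

Fix equivariant normal forms near the fixed set. Let $\tau$ be a non-extremal critical value. For $t$ slightly below $\tau$, let $Z_t\subset M_t$ be the set that flows into the fixed set at level $\tau$ under the linear gradient flow. Its components are symplectic suborbifolds of three types, with $a,b,c>0$.

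| Type | Weights | $\tau$ | Component of $Z_t$ | Effect of crossing $\tau$ |
|---|---|---|---|---|
| I | $(-a,b,c)$ | $a-b-c$ | a point | weighted blow-up |
| II | $(a,-b,-c)$ | $b+c-a$ | $\mathbb P(b,c)$ with normal bundle $\mathcal O(-a)$ | contraction |
| III | $(-a,b,0)$ | $a-b$ | a copy of the fixed surface | its order changes from $a$ to $b$ |

A type II curve lies in $\Sigma$ exactly when $\gcd(b,c)>1$, and a type III curve exactly when $a>1$.

Now let $Y$ be a closed symplectic four-manifold with $b_1=0$, $b^+=1$ and a tame almost complex structure. A *curve* is an irreducible pseudoholomorphic curve, and an *effective* class is a sum of classes of curves. The *positive cone* consists of the classes of positive square and positive area. We use these standard facts (see [MS] and [Mc1, Lemma 2.2]).

- **(F1)** A curve with $C^2<0$ and $K_Y\cdot C<0$ is an embedded $(-1)$-sphere.
- **(F2)** Embedded holomorphic spheres of square $n\ge-1$ are regular. Their class stays effective along any path of tamed structures, with a representative through any $n+1$ points.
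- **(F3)** Every rational class in the positive cone has an effective multiple.
- **(F4)** Nonzero classes in the closed positive cone pair positively, unless they are proportional and of square zero.
- **(F5)** Suppose a path of structures is fixed near a holomorphic normal crossing divisor $\bigcup D_i$ and finitely many points, and is generic elsewhere. Then every curve of negative square other than the $D_i$ is a $(-1)$-sphere.

For (F5), a curve of geometric genus $g$ that leaves the fixed neighbourhood satisfies $c_1\cdot C+g-1\ge0$, and adjunction applies. Any other curve $C\ne D_i$ has class $\sum m_iD_i$ with $m_i\geq0$, as one sees by intersecting with transverse holomorphic discs. Hence $C^2\ge0$.

## 3. Curves and currents on reduced spaces

### 3.1. A positivity criterion

A *positive current* is a finite positive measure on the bundle of complex tangent lines, acting on two-forms.

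**Lemma 3.1.** *Let $T$ be a closed positive current on $Y$ and $C$ a curve. Then $1_CT=\lambda[C]$ for some $\lambda\ge0$. If $\lambda=0$, then $T\cdot C\ge0$.*

*Proof.* First, $T$ has no atoms. To see this, apply $T$ to $d(\chi(|x|/\varepsilon)\mu)$, where $\chi$ is a bump function, $\mu=O(|x|)$ and $d\mu$ tames $J$ at $x=0$. Then let $\varepsilon\to0$.

Let $u:S\to Y$ be the normalization of $C$. Near a critical point of $u$ there are coordinates $(z,w)$ in which its image is a multivalued graph $w=w_j(z)$, with $dw_j\to0$ as $z\to0$ [MS, Appendix E]. Choose a smooth normal bundle $N\subset u^*TY$ and a tubular map $\Phi:N\to Y$, with $\Phi(\zeta,w)=u(\zeta)+(0,w)$ near the critical points. Give $N$ a metric and connection that are trivial near these points. Let $\alpha$ be the angular form, with $d\alpha=-\Omega$.

Take a nonincreasing function $\chi(r)$, equal to $1$ near $0$ and supported in $r<\varepsilon$, with $|r\chi'|\le\varepsilon$. Then
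$$\theta=-\chi'\,dr\wedge\alpha+\chi\Omega$$
is a Thom form. Its sum over sheets $\Phi_*\theta$ is a continuous closed form dual to $C$, so $T(\Phi_*\theta)=T\cdot C$.

Let $Dw$ be the vertical projection of the connection. The first term of $\theta$ is $f(r)$ times the area form evaluated on $Dw$, where $f\ge0$ and $fr^2\le\varepsilon$. Since $J$ preserves $TC$, on each sheet
$$Dw(Jv)=j\,Dw(v)+O(r)|v|,$$
with $j$ the induced complex structure on $N$. So on $(v,Jv)$ the first term is at least
$$f\big(c_1|Dw(v)|^2-c_2r|Dw(v)||v|\big)\ge-c_3\varepsilon|v|^2,$$
for positive constants independent of $\varepsilon$.

The same bound holds with $\alpha$ replaced by $\alpha+\Phi^*\beta$, for any one-form $\beta$ on $Y$. Indeed, the extra term is $O\big(fr(|Dw(v)|+r|v|)|v|\big)$. Letting $\varepsilon\to0$ gives
$$T\cdot C\ge(1_CT)(\Omega-d\beta)\quad\text{for all }\beta.$$
Hence $1_CT$ is closed. By the constancy theorem [Fe, 4.1.31] it equals $\lambda[C]$. The same inequality gives the last claim. ∎

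**Lemma 3.2.** *Let $A$ lie in the positive cone and be nonnegative on all curves. Then $A\cdot T\ge0$ for every closed positive current $T$. Equality holds only if $T$ is a combination of curves orthogonal to $A$.*

*Proof.* By (F3), $A=[\sigma]+\sum m_kC_k$ with $\sigma$ a taming form and $m_k>0$. By Lemma 3.1, $T=T'+\sum\lambda_k[C_k]$ with $\lambda_k\geq 0$, $T'$ closed and positive, and $T'\cdot C_k\ge0$. Thus $A\cdot T\ge T'(\sigma)+\sum\lambda_kA\cdot C_k$. ∎

See [Zh] for related Nakai–Moishezon criteria.

### 3.2. Resolutions

Let $B$ be a regular reduced space. Call an almost complex structure $J$ on $B$ *adapted* if it is integrable near $\Sigma$. Let $\pi:Y\to|B|$ be the minimal resolution of the underlying space. Then $J$ induces a smooth almost complex structure on $Y$, and $D=\pi^{-1}(\Sigma)$ is a normal crossing divisor. Omitting $\pi^*$ from the notation, we have
$$K=K_Y+\Delta,\qquad \Delta\ge0\text{ supported on }D. \tag{2}$$

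Closed positive currents pass between $B$ and $Y$ as follows. Near $\Sigma$ they have plurisubharmonic potentials. These lift to orbifold charts, and invariant ones descend and pull back to any resolution. Isolated points cause no difficulty, since a closed positive current on a punctured ball in $\mathbb C^2$ extends [Ha]. The correspondence preserves pairings with $H^2(B;\mathbb R)$, because such classes have smooth representatives on $Y$ vanishing near the exceptional curves. Only currents supported on exceptional curves are lost.

In particular, if $\omega_t$ tames $J$, then the structure on $Y$ is tamed. Indeed, choose a combination $G$ of exceptional curves that is positive on each of them. By compactness, $A_t+\varepsilon G$ is positive on all closed positive currents of mass one. By Hahn–Banach it contains a taming form [Su].

We use two remarks on taming repeatedly.

- **(T1)** Along an orbifold curve, the splitting into tangent and normal planes is respected by every invariant complex structure and every invariant two-form. Tameness there depends only on orientations, so it persists along paths of symplectic forms.
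- **(T2)** At any point, the tame complex structures invariant under the isotropy group form a connected space.

Consequently, after an isotopy, the germ of $J$ along $\Sigma$ stays tame along any path of symplectic forms. Also, a symplectic suborbifold not contained in $\Sigma$ can be isotoped near its orbifold points so that it is holomorphic for some tame structure with that germ.

Call a curve in $Y$ **ordinary** if it is a component of $D$, a $(-1)$-sphere, or has nonnegative square. Otherwise call it **extraordinary**. The next lemma is where monotonicity enters.

**Lemma 3.3.** *Let $[s,\tau)$ consist of regular values, let $J$ be adapted and tamed by $\omega_s$, and let $t\in[s,\tau]$. Ordinary curves satisfy $A_t\cdot C\ge0$. If $s>0$, extraordinary curves satisfy $A_t\cdot C>0$.*

*Proof.* Extend $J$ to structures $J_t$ tamed by $\omega_t$, with the same germ along $\Sigma$. The first claim follows from (F2) and (F4), and by continuity at $t=\tau$. An extraordinary curve has $K\cdot C\ge K_Y\cdot C\ge0$ by (F1) and (2). By (1),
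$$A_t=\tfrac ts A_s+\big(\tfrac ts-1\big)K,$$
which gives the second claim. ∎

### 3.3. Isotopy of orbifold spheres

Consider a holomorphic suborbifold $L\cong\mathbb P(b,c)$ with normal bundle $\mathcal O(n)$. Call it *admissible* if:

- $\gcd(b,c)=1$ and $n>-b-c$; and
- in case $b,c>1$ and $bc\mid n$, the two orbifold curves meeting $L$ are disjoint.

The proper transform $\tilde L$ is an embedded sphere with $\tilde L^2+1=\chi(L,\mathcal O(n))$. Since $H^1(L,\mathcal O(n))=0$, we have $\tilde L^2\ge-1$, with equality if $n<0$.

**Lemma 3.4.** *Let $J_s$, $0\le s\le1$, be a path of tamed adapted structures, constant near $\Sigma$. Take finitely many disjoint admissible $J_1$-holomorphic suborbifolds. Assume, for each of them and each $s<1$, that:*

- *if $\tilde L^2=-1$, no effective $J_s$-representative of $[\tilde L]$ contains an extraordinary curve;*
- *if $\tilde L^2\ge0$, then $[\tilde L]$ is nonnegative on extraordinary $J_s$-curves.*

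*Then they extend to smooth families of disjoint $J_s$-holomorphic suborbifolds. The embedded $J_0$-spheres in each class $[\tilde L]$ form a connected set.*

*Proof.* Suppose $\tilde L^2=-1$, and take a $J_s$-representative $\sum m_kC_k$. Some $C_k$ has $C_k\cdot\tilde L<0$. It has negative square and is not in $D$, so it is a $(-1)$-sphere. Its $J_1$-representative contains $\tilde L$. A form taming $J_1$ is positive on all the $C_i$ by (F2) and (F4). Comparing areas shows that the representative is $C_k$ alone.

Suppose $\tilde L^2\ge0$, and put $l=\tilde L^2+1$. By hypothesis, (F2) and (F4), the class is nonnegative on all $J_s$-curves. For such a spherical class, reducible or multiple representatives consist of embedded spheres and form strata of real dimension at most $2l-2$ [LZ, Theorem 1.5 and Corollary 4.10]. So the $l$-tuples of distinct points lying on no such representative form a connected dense open set. Each of these tuples lies on a unique embedded sphere. Every embedded sphere arises in this way, by positivity of intersections.

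In both cases the embedded spheres form a nonempty connected set for each $s$. By regularity we can choose smooth families of them, distinct from each other and from the components of $D$. They are then disjoint.

It remains to descend to $B$. At a point of $L$ of order $b>1$, choose a chart $(z,x)$ with $L=\{x=0\}$ and $\mathbb Z_b$-weights $(1,k)$, $0\le k<b$. Then $(p,q)=(z^b,x/z^k)$ are coordinates on $Y$, and $\tilde L$ meets the component $D_1=\{p=0\}$ of $D$ once. A transverse disc $q=g(p)$ lifts to the smooth invariant disc $x=z^kg(z^b)$. Such charts cover all points of $D_1$ other than nodes of $D$.

The same holds for a component $D_2$ if $c>1$, and $\tilde L$ meets no other component. Finally, $D_1\cap D_2=\emptyset$. This follows from $\gcd(b,c)=1$ unless both are orbifold curves, which is the case $bc\mid n$ covered by admissibility. So our spheres meet $D$ transversally away from its nodes, and they descend to suborbifolds. ∎

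### 3.4. Removing extraordinary curves

If $J$ is integrable, then $b_1=0$ and $b^+=1$ give $H^1(\mathcal O)=H^2(\mathcal O)=0$, and $Y$ is projective.

**Lemma 3.5.** *Let $J$ be tame and integrable, with $-K$ in the positive cone. Let $Z$ be a union of holomorphic suborbifold curves such that $D'=D\cup\tilde Z$ has normal crossings. Then an arbitrarily small integrable deformation of $J$ keeps $Z$ holomorphic and has no extraordinary curves outside $\tilde Z$.*

*Proof.* By Riemann–Roch and (2), $-K_Y$ is big. The same holds on every small deformation of $(Y,D')$. Let $R$ be the positive part of its Zariski decomposition. Every curve with $K_Y\cdot C\ge0$ is orthogonal to $R$, so there are finitely many. Let $N$ be their union.

For each reduced subcurve $G\subset N$ we have $R\cdot(K_Y+G)=-R^2<0$. Hence $h^1(\mathcal O_G)=h^0(K_Y+G)=0$. So $N$ is a normal crossing union of smooth rational curves, as in [Sak].

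By Bogomolov–Sommese vanishing, no big line bundle maps nontrivially to $\Omega^1_Y(\log N)$. By Serre duality, $H^2(T_Y(-\log N))=0$. Therefore $H^2(T_Y)=0$, and the map
$$H^1(T_Y)\to\bigoplus_{C\subset N}H^1(\mathcal O_C(C))$$
is surjective. Components of $D'$ outside $N$ have $H^1(\mathcal O_C(C))=0$.

Thus $(Y,D')$ has a smooth versal deformation space. Moreover, each $C\subset N$ not in $D'$ fails to extend along some first-order deformation of the pair, since $C^2\le-2$.

On a very general fibre, every curve extends in every direction, by countability of the relative Douady space and Sard's theorem. Versality is open, so the preceding argument applies to that fibre and gives $N\subset D'$.

Finally, near each exceptional chain the pair is toric and $H^1(T_Y(-\log D'))=0$. The deformation is therefore trivial there. Contracting the chains and restoring the orbifold curves gives a deformation of $(B,Z)$. ∎

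## 4. Extending complex structures across a level

An invariant integrable complex structure $I$ on a slab $H^{-1}(t_1,t_2)$ is **weakly tame** if:

- $\omega$ tames $I$ at the fixed points;
- elsewhere $V=-I\xi$ satisfies $dH(V)>0$, and $\omega_t$ tames the structure induced on $TM/\langle\xi,V\rangle=TM_t$.

Tame structures are weakly tame. A tame integrable structure on a regular $M_t$ lifts to a weakly tame structure near that level, because $H^2(\mathcal O)=0$ makes the associated $\mathbb C^*$-orbibundle holomorphic.

**Lemma 4.1.** *A weakly tame structure on a closed Hamiltonian $S^1$-manifold or orbifold can be changed to a tame one with the same complex orbits.*

*Proof.* Away from the fixed set, take holomorphic coordinates on the local quotient and a holomorphic function $\zeta$ with $d\zeta(V)=1$. Let $h$ be an invariant real function, locally constant near the fixed set, with $1+dh(V)>0$. Replacing $\zeta$ by $\zeta+h$ defines a new global complex structure.

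Let $W$ be the $\omega$-orthogonal complement of $\langle\xi,V\rangle$, with the reduced complex structure $J$. Let $\beta$ be the antilinear part of $d(\zeta+h)|_W$, and put $k=(1+dh(V))/dH(V)$. On $\langle\xi,V\rangle$, the form $\omega$ is $k^{-1}$ times the area form of $d(\zeta+h)$. Completing the square shows that the new structure is tame exactly when
$$k\,\omega(w,Jw)>|\beta(w)|^2\qquad\text{for all }0\ne w\in W.$$
Adding a positive multiple of $dH$ to $dh$ increases $k$ and does not change $\beta$.

Take $h=u\,\lambda(H)+\kappa(H)$, where $\lambda(t)=t-\tau$ near each critical value $\tau$. Choose $u\ge0$ to vanish near the fixed set and to be large outside a neighbourhood on which $I$ is tame. This gives tameness near the critical levels. Then choose $\kappa'\ge0$ to vanish near the critical values and to be large elsewhere. ∎

**Regluing.** The flow of an invariant gradient-like field identifies $E=P\times\mathbb R$ with an open subset of $M$, where $P$ is a regular level. Suppose the action of $\mathbb C^*=S^1\times\mathbb R$ on $E$ is holomorphic for $I$, with quotient $(B,J)$. Let $g_t$ be a family of equivariant diffeomorphisms of $E$ that varies only on a compact interval of regular values.

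Pull $I$ back by the map
$$x\mapsto\kappa(H(x))\cdot g_{H(x)}(x),$$
where the real number $\kappa$ acts by the flow. Take $\kappa$ nondecreasing, steep on that interval, and locally constant outside a slightly larger one. The map is then a diffeomorphism. The new structure has gradient-like $V$, and its reduction at level $t$ is $g_t^*J$. Outside the larger interval it equals $g_t^*I$.

**Proposition 4.2.** *Let $[t_0,\tau)$ consist of regular values, with $\tau<H_{\max}$. Let $I$ be weakly tame near level $t_0$, with reduction $J$ on $B=M_{t_0}$. Assume:*

- **(H1)** *the curves of $Z_t$ extend to smooth families of disjoint symplectic suborbifolds of $M_t$, $t_0\le t<\tau$, which are $J$-holomorphic at $t_0$;*
- **(H2)** *every other extraordinary $J$-curve has $A_\tau\cdot C>0$.*

*Then the germ of $I$ extends to a weakly tame structure near $H^{-1}[t_0,\tau]$.*

We allow $\tau$ to be regular, in which case $Z_t$ is empty.

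*Proof.* **Step 1: an extension that is tame along the special loci.** Extend $V$ to a gradient-like field that is linear near the fixed set, and extend $I$ to $E$ by its flow. We construct a family $g_t$, equal to the identity near $t_0$ and to a fixed $g$ near $\tau$, such that:

(a) $g^*I$ extends to a tame complex structure near the fixed points of level $\tau$;

(b) $g_t$ maps $Z_t$ to a fixed $J$-holomorphic set $Z$, and $\omega_t$ tames $g_t^*J$ along $\Sigma\cup Z_t$.

Start with the family given by (H1) and equivariant isotopy extension, and transport the points of $Z_t$ by it. We adjust its final germ at each component to obtain (a).

*Type I.* The slice theorem gives a biholomorphism from the linear model with any prescribed equivariant complex-linear isomorphism as derivative. By (T2), the derivatives of $g_t$ can be chosen to end at such a map while keeping $g_t^*J$ tame at the point. We keep $g_t^*J$ tame in the same way, up to level $\tau$, at isolated points of $\Sigma$ outside $Z$.

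*Type II.* Let $F$ be the corresponding $J$-holomorphic curve. Write $\mathcal O(k)$ for the sheaves of homogeneous functions on $E$, indexed so that the model coordinates $x,y,z$ have degrees $-a,b,c$. Since $F$ is a sphere with at most two special points, $E|_F\cong\mathbb C^2\setminus0$, with coordinates $y,z$.

Since $F^2<0$, the curve has a small strictly pseudoconvex neighbourhood $U$. We have $H^1(F,\mathcal O(k))=0$ for $k\ge0$, and the conormal bundle is $\mathcal O(a)$. The theorem on formal functions gives $H^1(U,\mathcal O(k))=0$ for $k\ge0$. Hence $\mathcal O(F)\cong\mathcal O(-a)$ on $U$, which gives a section $x$ cutting out $F$. Also $y$ and $z$ extend to $U$. Then $(x,y,z)$ identifies the germ of $E$ over $F$ with the linear model.

This identification is isotopic to the given one. Indeed, equivariant germs preserving the tangent and normal orientations form a connected group. This is because both the orientation-preserving diffeomorphism group of a sphere fixing at most two points and the gauge group $\mathrm{Map}(F,S^1)$ are connected.

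*Type III.* Near the curve, $E$ has charts $\{(z,x,y):x\ne0\}$ with weights $(0,-a,b)$, in which $(z,x^by^a)$ are coordinates on $Y$. The transition maps multiply $x$ and $y$ by invariant units, so they extend across $x=0$. This completes $E$ by a fixed curve.

Choose a smooth retraction onto the curve in $Y$, and identify the line bundles of $x$ and $y$ with pullbacks under it. This identifies the completion smoothly and $\mathbb C^*$-equivariantly with its normal bundle, near $y=0$. The derivative of the given germ, made complex-linear by a homotopy, identifies this normal bundle with the one in $M$. The resulting germ is isotopic to the given one, by uniqueness of tubular neighbourhoods. The transported complex structure respects the weight splitting along the fixed surface, so it is tame there.

This proves (a), and hence (b) along $Z_t$ for $t$ near $\tau$. Along orbifold curves, (b) follows from (T1). Along another curve of $Z_t$, the structure $g_t^*J$ is block triangular for the symplectic splitting, with positively oriented diagonal blocks. Composing $g_t$ with a shear along the curve changes the off-diagonal block affinely and can make it zero. So the shears giving tameness form a nonempty convex set. Choose them smoothly in $t$, and zero near both ends. This gives (b).

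Regluing now yields an integrable structure $I^0$ near $H^{-1}[t_0,\tau]$. From now on, use its gradient-like field to identify reduced spaces. Its reduction is then the constant structure $J$.

**Step 2: a comparison family.** Choose $J_s$, $t_0\le s\le\tau$, tamed by $\omega_s$ and equal to $J$ near $\Sigma\cup Z$. For $s=\tau$, tameness is meant away from $Z$. Take $J_{t_0}=J$, and take the family generic for $s>t_0$.

We claim that for $s\le t\le\tau$, the class $A_t$ is positive on every $J_s$-curve except the *contracted* ones. These are the $\pi$-exceptional curves and, if $t=\tau$, the type II curves.

For $s=t$ this is tameness, and the same covers the components of $D\cup Z$. For curves of nonnegative square use (F4). A $(-1)$-sphere $C$ is $J_t$-effective, so $A_t\cdot C\ge0$. If equality holds, $[C]$ is a sum of contracted curves, and $C^2<0$ forces $C$ to be one of them. By (F5), other curves occur only for $s=t_0$. There (H2) and the linearity of $A_t$ apply.

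**Step 3: taming forms at one level.** Let $\mathcal G$ be the space of invariant one-forms $\gamma$ on $M$ with $\gamma(\xi)=0$. Away from the fixed set, transport $J_s$ to $Q=\ker dH\cap I^0\ker dH$. Near the fixed set it agrees with $I^0$.

Let $\Lambda(s,t)$ consist of the $J_s$-complex lines in $Q$ along $H^{-1}(t)$, together with all $I^0$-complex lines at the fixed points of that level. This set is compact. We claim that for $s\le t\le\tau$, some form $\omega+d\gamma$ with $\gamma\in\mathcal G$ is positive on $\Lambda(s,t)$.

Otherwise Hahn–Banach gives a probability measure $T$ on $\Lambda(s,t)$ with
$$T(d\gamma)=0\quad(\gamma\in\mathcal G),\qquad T(\omega)\le0.$$
If $t$ is regular, $T$ defines a nonzero closed positive current on $B$. This contradicts §3.2, Step 2 and Lemma 3.2.

Suppose $t=\tau$ is critical. Let $q$ be the quotient map of the level, which is $(z,x^by^a)$ near a fixed surface. Near the fixed set $F_\tau$ of this level write
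$$\omega=r^*(\omega|_{F_\tau})+d\lambda.$$
Here $r$ is an invariant retraction, factoring smoothly through $(z,x^by^a)$ at fixed surfaces, and $\lambda$ is invariant and vanishes along $F_\tau$. Then $\lambda(\xi)=H-\tau$. Cut $\lambda$ off outside a neighbourhood of $F_\tau$.

On the level set, $\omega-d\lambda$ descends to a closed form representing $A_\tau$. It vanishes near the components of types I and II, and is smooth on $Y$ near those of type III. The current $q_*T$ is closed and positive off the images of the isolated fixed points. By §3.2 it gives a closed positive current on $Y$. Step 2 and Lemma 3.2 yield
$$T(\omega-d\lambda)\ge0,$$
with equality only if $q_*T$ vanishes off those points.

Now multiply $\lambda$ by an invariant cutoff that vanishes within distance $\varepsilon$ of $F_\tau$ and equals $1$ beyond $2\varepsilon$. On the level set the product agrees with an element of $\mathcal G$. Its differential is bounded independently of $\varepsilon$. Hence
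$$T(d\lambda)=(1_{F_\tau}T)(d\lambda)\ge0,$$
because along $F_\tau$ the form $d\lambda$ is the normal part of $\omega$.

Since $T(\omega)\le0$, both inequalities are equalities. So $T$ is carried by lines at fixed points with neither a tangential nor a normal component. This is impossible.

**Step 4: Moser's argument.** For $\rho\in[0,1]$ put $s(\rho,t)=t_0+\rho(\min(t,\tau)-t_0)$. Positivity on $\Lambda(s(\rho,t),t)$ is open in $(\rho,t)$ and convex in $\gamma$. Multiplying $\gamma$ by a function of $H$ adds a multiple of $dH\wedge\gamma$ to its differential, and this vanishes on all the planes concerned.

A partition of unity in $(\rho,t)$ therefore gives forms $\gamma^\rho\in\mathcal G$ such that $\omega+d\gamma^\rho$ is positive on $\Lambda(s(\rho,t),t)$, for all $t$ up to slightly beyond $\tau$. We may take $\gamma^1=0$, and $\gamma^\rho=0$ near level $t_0$.

The forms $\omega+d\gamma^\rho$ have moment map $H$. They have nondegenerate reductions and are tame at the fixed points, so they are symplectic. Moser's vector field preserves $H$, because $\partial_\rho\gamma^\rho(\xi)=0$. It integrates to an equivariant diffeomorphism $\varphi$, equal to the identity near level $t_0$, with $\varphi^*(\omega+d\gamma^0)=\omega$. Then $\varphi^*I^0$ is weakly tame. ∎

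## 5. Extending over the maximum

Suppose the maximum is a point or a sphere, and let $t>0$ be close to $H_{\max}$. Then $B=M_t$ is toric. It is a weighted projective plane or a $\mathbb P(b,c)$-bundle over $S^2$.

**Lemma 5.1.** *The equivariant diffeomorphisms of $H^{-1}(t)$ that preserve $\omega$ and act trivially on $H^2(B;\mathbb R)$ form a connected group.*

*Proof.* The gauge group is connected, so it suffices to isotope the induced symplectomorphism $\varphi$ of $B$ to the identity. For a smooth $S^2$-bundle over $S^2$ this is due to Gromov and Abreu–McDuff [AM]. In the other cases we follow their method.

Define a toric divisor $L$ as follows.

- If $B=\mathbb P(w_1,w_2,w_3)$ with $w_1\le w_2\le w_3$, take $L=\{z_1=0\}$. It is either an orbifold curve or admissible.
- In the bundle case, take the union of an orbifold section and a toric fibre. The fibre is admissible.

The map $\varphi$ preserves each orbifold curve. For an admissible component $L'$, equivariance shows that the proper transforms of $L'$ and $\varphi(L')$ meet the same components of $D$, so they are homologous. Lemma 3.4 applies, by Lemma 3.3: in the first case $A_{H_{\max}}=0$, so there are no extraordinary curves, and in the second $A_{H_{\max}}$ is a positive multiple of the fibre class. Thus after a Hamiltonian isotopy, $\varphi$ preserves each component of $L$.

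Each component is a sphere with at most two distinguished points, counting the node of $L$. Its symplectomorphism group and the gauge group of its normal bundle are connected. This remains true when they are required to be trivial near the node. The symplectic neighbourhood theorem therefore lets us isotope $\varphi$ to be the identity near $L$.

Now $B\setminus L=\Omega/\Gamma$, with $\Omega\subset\mathbb C^2$ a star-shaped toric domain and $\Gamma\subset T^2$ finite. The map $\varphi$ lifts to a compactly supported $\Gamma$-equivariant symplectomorphism of $\Omega$. These form a contractible group, by the equivariant Gromov theorem [CP, Theorem 3.29]. ∎

**Proposition 5.2.** *Let $t_0>0$, and suppose $[t_0,H_{\max})$ consists of regular values. Then every weakly tame germ at level $t_0$ extends to $H^{-1}[t_0,H_{\max}]$.*

*Proof.* Suppose the maximum is four-dimensional. Then $B$ is smooth, and $E$ is completed by a zero section. The forms $\omega_t$ extend smoothly to $t=H_{\max}$, and tameness along the maximum is tameness of $J$ by this last form. Steps 2–4 above apply with $Z=\emptyset$ and one-forms pulled back from $B$. Condition (H2) holds by Lemma 3.3.

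In the other cases, Proposition 4.2 and Lemma 3.3 extend $I$ to any level below the maximum. We next complete $E$ smoothly.

*Isolated maximum.* The affine cone over $(B,J)$ completes $E$ by a normal isolated singularity. Interpolating between a Kähler form and $\omega_t$, Gray's theorem shows that its link is the standard contact $S^5$. McLean [ML] proved that a normal isolated threefold singularity with this link is smooth. The action linearizes there. Its weights are those of $M$, since the action on the link determines them.

*Spherical maximum.* The surface $Y$ has $b_2=2$. The fibre class is nef by Lemma 3.3, has square zero, and has $K_Y$-degree $-2$. So it defines a ruling of a Hirzebruch surface, and the orbifold curves are disjoint sections. Locally over the base, $E$ is the product of a disc with $\mathbb C^2\setminus0$. The transition maps extend over the origin by Hartogs' theorem.

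Let $n_1,n_2$ be the normal degrees of the added sphere. Then $e^2$ determines $n_1/b+n_2/c$, and $A_{H_{\max}}$ determines $n_1+n_2$. So the normal bundle is smoothly and equivariantly isomorphic to the one in $M$.

In both cases we obtain a tame complex structure $I'$ near the maximum of $M$. At a nearby level $t$ we also obtain an equivariant biholomorphism between the $\mathbb C^*$-bundles of $I'$ and $I$. The induced map $\varphi$ satisfies $\varphi^*J=J'$. It preserves $K$ and $e$, which span $H^2(B;\mathbb R)$.

Both $\omega_t$ and $\varphi^*\omega_t$ tame $J'$. Moser's argument and Lemma 5.1 therefore give an isotopy from the identity to $\varphi$ along which the pullback of $J$ stays tame. Reglue along this isotopy in a short interval of levels. ∎

## 6. Proof of Theorem 4

Necessity is clear. The second assertion follows from the first, in the weakly tame form proved below, and the lifting remark at the start of §4.

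Suppose we have a weakly tame structure near $H^{-1}(0)$. We extend it upward, one critical level at a time. Let $t_0>0$, and let the next critical value $\tau$ be non-extremal. Condition (H2) holds by Lemma 3.3.

For (H1), curves in $\Sigma$ are automatically holomorphic. These include all type III curves, since $a-b=\tau>0$. Any other curve $L$ of $Z_t$ has type II, with $\gcd(b,c)=1$ and $a<b+c$. It is admissible, with $\tilde L^2=-1$ and $A_\tau\cdot\tilde L=0$.

Choose adapted structures $J_t$ tamed by $\omega_t$ and constant near $\Sigma$. Let them start at $J$ and end, near $\tau$, at a structure making these curves holomorphic, after the local isotopy of §3.2. By Lemma 3.3, no representative of $[\tilde L]$ contains an extraordinary curve. Lemma 3.4 gives (H1).

Propositions 4.2 and 5.2 thus extend the structure over $\{H\ge0\}$. Inverting the action treats $\{H\le0\}$. By Lemma 4.1, $M$ has an invariant tame integrable structure $I$.

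The manifold $(M,I)$ is Moishezon. Indeed, an open set $E$ is a $\mathbb C^*$-orbibundle over a projective orbifold, so it has three algebraically independent homogeneous meromorphic functions. These extend across successive critical levels. In linearizing coordinates the missing set is a coordinate subspace. In codimension at least two, Levi's extension theorem applies. In codimension one the missing set is $\{x=0\}$, with weights $(-a,b,c)$ up to sign and $b,c\geq0$. The function is then a power of $x^{1/a}$ times a meromorphic function of $(yx^{b/a},zx^{c/a})$, so it is meromorphic.

The $(1,1)$-part of $\omega$ is a $\partial\bar\partial$-closed Hermitian form. By Chiose [Chi], a manifold in Fujiki's class $\mathcal C$ with such a form is Kähler. Hence $M$ is projective.

If $\kappa$ is a Kähler form, then $\omega-\varepsilon\kappa$ still tames $I$ for small $\varepsilon$. So $c_1-\varepsilon[\kappa]$ is nef, and $c_1$ is ample. Choose an invariant Kähler form in the class $c_1$. The segment joining it to $\omega$ consists of invariant taming forms, and equivariant Moser completes the proof. ∎

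## 7. Applications

In this section $Z_t$ refers to $\tau=0$, and $t<0$ is close to $0$.

**Proposition 7.1.** *Suppose $M_t$ has a tame integrable structure making the curves of $Z_t$ holomorphic, possibly after a symplectic isotopy of their union. Then $M$ is algebraic.*

*Proof.* By (1), $-K=A_0$, which lies in the positive cone. Condition (H1) holds by assumption, and Lemma 3.5 makes (H2) vacuous. Proposition 4.2 gives a weakly tame structure near level $0$. Now apply §6. ∎

### 7.1. Fixed surfaces of positive genus

**Proposition 7.2.** *If there is a fixed surface of positive genus, then $M$ has a four-dimensional fixed component and is algebraic.*

*Proof.* Such a surface is non-extremal. If one of its weights has modulus $m\ge2$, it is an extremum of a four-dimensional component of the $\mathbb Z_m$-fixed set. The other extremum is a surface of the same genus. As in [LP], we get a chain of such surfaces with weights $(-m_{i-1},m_i)$, where $m_0=m_{k+1}=1$ and the other $m_i$ are at least $2$.

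The difference of consecutive levels is $2m_i-m_{i-1}-m_{i+1}$. It is a positive multiple of $m_i$, since gradient spheres have integral area. Thus $m_i=m_{i-1}+m_{i+1}$, which cannot hold for two consecutive indices. There remain two cases:

- one surface with weights $(-1,1)$ at level $0$, for which we put $m=1$;
- two surfaces at levels $\pm1$ joined by a $\mathbb Z_2$-fixed four-manifold, for which we put $m=2$.

In the second case that four-manifold has no fixed point at level $0$, since two even weights and one odd weight cannot sum to zero.

Let $C$ be the corresponding curve in the reduced spaces, and $C^2$ its square in the underlying surface. Adjunction gives $0<A_0\cdot C\le C^2/m$. Put $v(t)=(A_t^2)^{1/2}$. Since $b^+=1$, we have $A_s\cdot C\ge v(s)\sqrt{C^2}$ at the levels $s$ concerned. Hence $v(0)\le\sqrt{C^2}/m$.

The function $v$ is concave between critical values, again because $b^+=1$. By the jump formula [GLS], isolated fixed points do not change $v'$. A fixed surface $F$ at level $s$ with weights $(-a,b)$ lowers $v'$ by $\omega(F)/(ab\,v(s))$. So $v$ is concave, and each of our surfaces lowers $v'$ by an amount $\delta_s\ge\sqrt{C^2}/m\ge v(0)$.

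If $[-2,2]\subset H(M)$, concavity gives
$$v(0)\ge\frac{v(-2)+v(2)}2+\sum_s\Big(1-\frac{|s|}2\Big)\delta_s\ge v(0).$$
Equality forces $v(2)=0$, with $v$ linear near $2$. But a maximum at level $2$ is a surface, where $v^2$ has a simple zero. This is a contradiction.

So an extremum lies at level $\pm1$ and is four-dimensional. Invert the action if necessary so that it is the minimum. The action is then free on $H^{-1}(-1,0)$. Thus $m=1$, and $B=M_t$ is diffeomorphic to a del Pezzo surface.

The only possible isolated fixed points at level $0$ have weights $(2,-1,-1)$. Suppose there is one. Then $B\ne\mathbb P^2$, so $v(0)<3$. Since $v(-1)\ge1$,
$$v'(0^+)\le v(0)-v(-1)-\delta_0\le-1.$$
Hence $H_{\max}\le2$. The $\mathbb Z_2$-sphere rising from the point must then end on a maximum at level $2$. The weights there are $(-1,-1,0)$, a contradiction.

Thus $Z=Z_t$ consists of fixed surfaces, and the Euler class jumps by $[Z]$ at level $0$. This gives
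$$A_{-1}+A_1=2c_1(B)-[Z].$$
Both $A_{\pm1}$ are integral classes in the positive cone, and $A_{-1}$ is the symplectic class of the minimum. If $B=\mathbb P^2$, then $Z$ is connected of degree at most $4$.

Otherwise let $f$ be a ruling class. Positive genus gives $C\cdot f\ge2$, and the other components of $Z$ meet $f$ nonnegatively. Hence $Z\cdot f=C\cdot f=2$ and $A_{-1}\cdot f=1$. If $b_2(B)\ge3$, we could take $f$ to be a sum of two exceptional classes, giving $A_{-1}\cdot f\ge2$. So $B$ is an $S^2$-bundle. Any other component of $Z$ would be a multiple of $f$ and would meet $C$. Thus $Z=C$.

Siebert and Tian [ST, Theorems B and C, and the remark after B] treat connected symplectic surfaces with $c_1>0$, of degree at most $17$ in $\mathbb P^2$ or of degree at most $7$ over the base of an $S^2$-bundle over $S^2$. They show that these are symplectically isotopic to holomorphic curves for the generic Kähler structure. Proposition 7.1 applies. ∎

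### 7.2. Proof of Theorem 1

By Proposition 7.2 we may assume that all fixed surfaces are spheres. By $(\star)$, every non-minimal fixed point at a negative level has type I. At level $0$ there are only type I points and spheres with weights $(-1,1,0)$.

The reduced spaces at negative levels are therefore blow-downs of $M_t$. On each of them, $-K$ is the orthogonal projection of $A_0$ along a negative definite subspace. So $-K$ lies in the positive cone.

Just above the minimum the reduced space is Kähler. It is either toric or diffeomorphic to a del Pezzo surface, and every symplectic form on the latter is Kähler (see [Sal]). Before each negative critical level apply Lemma 3.5. Both (H1) and (H2) are then vacuous, and Proposition 4.2 crosses the level. One more application of Lemma 3.5 gives a tame integrable $J$ on $M_t$ with no extraordinary curves.

The curves of $Z_t$ are disjoint spheres in the smooth locus, with $c_1\cdot L=A_0\cdot L>0$. Hence they are admissible. Join $J$ to a tame structure making them holomorphic, by a tame path that is constant near $\Sigma$ and generic elsewhere. By (F5), Lemma 3.4 applies. Proposition 7.1 finishes the proof. ∎

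### 7.3. Proof of Corollary 2

For (1), invert the action if necessary so that it is free on $H^{-1}(\frac12)$. A point violating $(\star)$ lies at level $b+c-a\le0$. The gradient sphere rising from it has stabilizer $\mathbb Z_a$ and area at least $1$. It therefore reaches level at least $b+c\ge1$, contradicting freeness.

Case (2) is a special case of (1). Case (3) follows from Proposition 7.2, since $H$ is a perfect Morse–Bott function. In case (4), if $(\star)$ fails, then all index-two points have negative level, so $(\star)$ holds for the inverse action. ∎

### 7.4. Proof of Theorem 3

Choose the normal forms $T^2$-equivariantly. A complementary circle acts on $B=M_t$, with a moment map $h$, and preserves $Z_t$. We build a weakly tame structure for this four-dimensional action. Its reduced spaces are two-dimensional, so every complex structure on them with the correct orientation is tame.

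Near the fixed set in $B$, choose linear tame complex models in which the curves of $Z_t$ are coordinate axes or normal fibres. Extend their gradient fields to an invariant gradient-like field tangent to $Z_t$. Every curve of $Z_t$ is then fixed or is the closure of one $\mathbb C^*$-orbit. Extend the complex structure from the minimum of $h$ along the flow.

At an interior critical level, only finitely many orbits flow into fixed points. Match the structure with the local models near them by the slice theorem and regluing, as for type I in Proposition 4.2. The isotopies of the reduced surface can be chosen to fix the points coming from $Z_t$.

If the maximum of $h$ is a surface, complete by the zero section. If it is a point, the last reduced space is a sphere with at most two orbifold points and at most one further point coming from $Z_t$. By uniformization, its two complex structures differ by an isotopy fixing these points. Holomorphic orbibundles on it are determined by their topological type, and the gauge group is connected. So we can reglue to the model at the maximum.

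Lemma 4.1 now gives a tame integrable structure on $B$ for which the curves of $Z_t$ are holomorphic. Apply Proposition 7.1. ∎
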